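\documentclass[11pt,letterpaper]{article}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\A}{\bar a}
\newcommand{\B}{\bar b}
\newcommand{\X}{\bar x}
\newcommand{\Y}{\bar y}

\begin{document}

\title{A non-Hopfian cubulated group\\ and chains of algebraic subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a compact non-positively curved square complex whose fundamental group is isomorphic to a proper quotient of itself. Thus the Hopf property, which holds for every finitely generated group whose Zariski topologies are Noetherian, fails for cocompactly cubulated groups and for biautomatic groups. Our group is acylindrically hyperbolic, and we show that the fundamental group of any such complex must be. We also show that both chain conditions on algebraic subgroups can fail in a cubulated acylindrically hyperbolic group, and we answer a question of Jacobson by proving that a relatively hyperbolic group inherits the ascending chain condition from its peripheral subgroups.
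\end{abstract}

\vspace{-2mm} \hspace{3mm} \textbf{MSC Subject Classification:} 20F65, 20F67, 20F70, 20E08.

\tableofcontents

\section{Introduction}

Let $\Gamma$ be a group. An element $w$ of the free product $\Gamma \ast F(\zeta_1,\ldots,\zeta_n)$ determines an \textit{equation} $w=1$ in $n$ unknowns. The \textit{Zariski topology} on $\Gamma^n$ is the coarsest topology in which the solution set of every equation is closed, and a subgroup of $\Gamma$ is \textit{algebraic} if it is Zariski closed. Centralizers are the basic examples.

\begin{defn}
The group $\Gamma$ is \textit{equationally Noetherian} if every system of equations in finitely many unknowns is equivalent to a finite subsystem. Equivalently, the Zariski topology on $\Gamma^n$ is Noetherian for every $n$ \cite{BMR}. The group $\Gamma$ is \textit{Hopfian} if every surjective homomorphism $\Gamma\to\Gamma$ is injective.
\end{defn}

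Finitely generated equationally Noetherian groups are Hopfian (Lemma \ref{noeth}). This is the best known group-theoretic consequence of the chain condition.

\begin{ex}
Linear groups are equationally Noetherian \cite{BMR}. So are hyperbolic groups \cite{Sela,RW}, groups hyperbolic relative to equationally Noetherian subgroups \cite{GH}, and free-by-cyclic groups \cite{KV}.
\end{ex}

In \cite{J}, Jacobson describes the non-elementary algebraic subgroups of an acylindrically hyperbolic group and deduces that an ascending chain of algebraic subgroups either stabilizes or is elliptic. Groves and Hull \cite{GH} similarly reduce equational Noetherianity of such a group to sequences of homomorphisms with bounded displacement. Acylindrical hyperbolicity cannot control what is left over, since any non-trivial group is a free factor of an acylindrically hyperbolic group. One therefore wants to know whether a geometric action on a well-behaved non-positively curved space supplies the missing control. We study this problem for cube complexes.

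\begin{defn}
A group is \textit{cubulated} if it acts properly and cocompactly on a CAT(0) cube complex.
\end{defn}

Virtually special groups are linear \cite{HW} and hence Hopfian. There are cubulated groups which are not residually finite \cite{Wcsc,BM}, but that alone says nothing about the Hopf property; simple groups, for instance, are Hopfian. Non-Hopfian CAT(0) groups were constructed by Wise \cite{Whopf} and by Leary and Minasyan \cite{LM}. Neither construction is cubical. Wise's group is not cubulated, by \cite{Wtub}, and the non-Hopfian groups of Leary and Minasyan are not even biautomatic. To the best of our knowledge, no non-Hopfian cubulated group was previously known. Our main result provides one.

\begin{thm}\label{main}
Let
\[
G=\left\langle a,b,x,y,s,t \;\middle|\;
\begin{array}{c}
axbx=ayb^{-1}y=ax^{-1}ay^{-1}=bybx^{-1}=1,\\
sa^3s^{-1}=x,\qquad ta^3t^{-1}=y^{-1}
\end{array}\right\rangle .
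\]
\begin{itemize}
\item[(a)] $G$ is the fundamental group of a compact non-positively curved square complex.
\item[(b)] $G$ is acylindrically hyperbolic.
\item[(c)] The assignment
\[
a\mapsto a^3,\quad b\mapsto b^{-3},\quad x\mapsto y^{-3},\quad y\mapsto x^{-3},\quad s\mapsto t,\quad t\mapsto s
\]
defines an endomorphism $\theta$ of $G$ which is surjective and not injective.
\end{itemize}
\end{thm}

The outline of the construction goes back to Baumslag and Solitar \cite{BS} and is also that of \cite{Whopf}. One starts with a group admitting a power map and adds stable letters which put the missing roots back into the image. The difficulty for cube complexes is that stable letters preserve translation lengths, so the shortest elements cannot be recovered directly in this way. We replace the free abelian base group by an arithmetic lattice in a product of two trees in characteristic $3$, whose power map comes from the Frobenius endomorphism. After rescaling one of the trees, the stable letters recover the generators in the long direction. The relations of the lattice then recover those in the short direction.

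Lattices of this kind were constructed by Stix and Vdovina \cite{SV}, and their power endomorphisms appear in work of Bondarenko \cite{Bon}. Shepherd \cite{Shep} used an HNN extension of a lattice in a product of trees for a different purpose. We verify everything that we need about our lattice by hand.

Theorem \ref{main} has the following consequences. All of the results below are proved in Section \ref{appl}.

\begin{cor}\label{classes}
There exist
\begin{itemize}
\item[(a)] a non-Hopfian biautomatic group;
\item[(b)] a non-Hopfian group with a finite $C(4)$--$T(4)$ presentation;
\item[(c)] a cubulated group whose exponential growth rates, taken over all finite generating sets, have no minimum.
\end{itemize}
\end{cor}

Lattices in products of trees are the usual source of exotic cubulated groups, and one might expect to find a non-Hopfian group among them. A superrigidity theorem of Shalom rules this out, and it follows that part (b) of Theorem \ref{main} is forced.

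\begin{thm}\label{lattice}
Every group acting freely and cocompactly on a product of two locally finite trees is Hopfian. Consequently, if the fundamental group of a compact non-positively curved square complex is not Hopfian, then it is acylindrically hyperbolic.
\end{thm}

Finally, we turn to algebraic subgroups. The non-stabilizing chain in \cite[Ex.\ 4.4]{J} lies in an infinitely generated group. Combining $G$ with the doubling idea of \cite{Wcsc} gives an example in which all of the chain conditions discussed so far fail at once.

\begin{cor}\label{chains}
There is a non-Hopfian, cubulated, acylindrically hyperbolic group containing both an infinite strictly ascending chain and an infinite strictly descending chain of centralizers.
\end{cor}

On the other hand, relative hyperbolicity cannot create ascending chains. The next theorem answers \cite[Question 4.5]{J}. Its proof follows the two steps proposed there.

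\begin{thm}\label{relhyp}
Let $\Gamma$ be hyperbolic relative to a collection of subgroups $\{H_\lambda\}_{\lambda\in I}$. If every ascending chain of algebraic subgroups of each $H_\lambda$ stabilizes, then every ascending chain of algebraic subgroups of $\Gamma$ stabilizes.
\end{thm}

\section{Preliminaries}

\subsection{The Hopf property}

Finitely generated residually finite groups are Hopfian, by a theorem of Malcev. We recall two other standard facts.

\begin{lem}\label{noeth}
A finitely generated equationally Noetherian group is Hopfian.
\end{lem}

\begin{proof}
Let $\Gamma$ have $n$ generators, and let $\theta$ be a surjective endomorphism with non-trivial kernel. Then $\ker\theta^k\subsetneq\ker\theta^{k+1}$ for all $k$. The endomorphisms of $\Gamma$ which kill $\ker\theta^k$ form a Zariski closed subset $Z_k$ of $\Gamma^n$. These sets decrease, and $\theta^k\in Z_k\setminus Z_{k+1}$.
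\end{proof}

\begin{lem}\label{finind}
A finitely generated group $\Gamma$ with a Hopfian subgroup $\Gamma_0$ of finite index is Hopfian.
\end{lem}

\begin{proof}
If $\theta$ is a surjective endomorphism of $\Gamma$, then taking preimages under $\theta$ permutes the finitely many subgroups of index $[\Gamma:\Gamma_0]$. Hence $\theta^{-k}(\Gamma_0)=\Gamma_0$ for some $k\geq1$. Thus $\theta^k$ maps $\Gamma_0$ onto itself and its kernel lies in $\Gamma_0$, so this kernel is trivial.
\end{proof}

\subsection{Square complexes}

A complex built from unit squares is non-positively curved if and only if the link of each vertex has girth at least $4$ \cite[Ch.\ II.5]{BH}. In particular, it suffices for every link to be a simple bipartite graph.

\begin{lem}\label{roots}
Let $\Gamma$ be the fundamental group of a compact non-positively curved square complex. A non-trivial element of $\Gamma$ is an $n$-th power for only finitely many $n$.
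\end{lem}

\begin{proof}
The action of $\Gamma$ on the CAT(0) universal cover is free and cocompact. Hence the translation lengths $\|g\|$ of non-trivial elements have a positive lower bound, and $\|g^n\|=|n|\,\|g\|$ \cite[Ch.\ II.6]{BH}.
\end{proof}

Consider a one-vertex square complex whose edges are divided into \textit{horizontal} and \textit{vertical} ones, with the two types alternating around each square. It is called \textit{complete} if its link is the complete bipartite graph on the ends of the horizontal and the vertical edges. Equivalently, for each oriented horizontal edge $h$ and each oriented vertical edge $v$, the word $hv$ is read at exactly one corner of one square.

\begin{lem}\label{csc}
(\cite{Wcsc,BM}) The universal cover of a complete one-vertex square complex is a product of two trees. The horizontal edges and the vertical edges freely generate subgroups $\Lambda_h$ and $\Lambda_v$ of the fundamental group, and $\Lambda_h\cap\Lambda_v=\{1\}$.
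\end{lem}

\subsection{Acylindrically and relatively hyperbolic groups}

A group is \textit{acylindrically hyperbolic} if it has a non-elementary acylindrical action on a hyperbolic space; see \cite{Osin}. We use the following two results.

\begin{lem}\label{MO}
(\cite[Cor.\ 2.3]{MO}) Let $\Gamma$ be an HNN extension whose associated subgroups $C$ and $D$ are proper subgroups of the base group. If $C\cap gCg^{-1}$ is finite for some $g\in\Gamma$, then $\Gamma$ is acylindrically hyperbolic.
\end{lem}

\begin{lem}\label{Jac}
(\cite[Cor.\ 1.11]{J}) Let $\Gamma$ be acylindrically hyperbolic. If the union of an ascending chain of algebraic subgroups has unbounded orbits for some acylindrical action of $\Gamma$ on a hyperbolic space, then the chain stabilizes.
\end{lem}

Relative hyperbolicity is understood in the sense of \cite{ORel}, so neither finite generation nor finiteness of the peripheral collection is assumed. Let $\Gamma$ be hyperbolic relative to $\{H_\lambda\}_{\lambda\in I}$, let $S$ be a finite relative generating set, and let $\mathcal H=\bigsqcup_\lambda H_\lambda$. The Cayley graph $\mathrm{Cay}(\Gamma,S\sqcup\mathcal H)$ is hyperbolic, and $\Gamma$ acts on it acylindrically \cite[Prop.\ 5.2]{Osin}.

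Call two edges of this graph \textit{linked} if they are labeled by letters from the same $H_\lambda$ and lie in the same left coset of $H_\lambda$. An $\mathcal H$-edge of a cycle is \textit{isolated} if it is linked to no other edge of the cycle. The next lemma is immediate from \cite[Lem.\ 2.27]{ORel} and the linear relative isoperimetric inequality.

\begin{lem}\label{isolated}
For every $n$ there is a finite subset of $\Gamma$ which contains the label of every isolated edge of every cycle of length at most $n$ in $\mathrm{Cay}(\Gamma,S\sqcup\mathcal H)$.
\end{lem}

\section{Proof of the main result}

\subsection{A lattice with a power map}

We write $\A,\B,\X,\Y$ for the inverses of $a,b,x,y$. Let
\[
\Lambda=\langle a,b,x,y \mid axbx,\ ay\B y,\ a\X a\Y,\ byb\X\rangle ,
\]
and let $K_0$ be the complex of this presentation. We regard $a,b$ as horizontal and $x,y$ as vertical. Reading the four relators from each of their sixteen corners gives the following table. The entry in row $h$ and column $v$ is equal to $hv$ in $\Lambda$.
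\begin{equation}\label{table}
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|cccc}
   & x & \X & y & \Y\\ \hline
a  & \X\B & y\A  & \Y b & x\A\\
\A & \Y a & xb   & \X a & y\B\\
b  & \X\A & \Y\B & x\B  & ya\\
\B & yb   & xa   & \Y\A & \X b
\end{array}
\end{equation}
Every pair $(h,v)$ occurs, so each occurs at exactly one corner, and $K_0$ is complete. By Lemma \ref{csc}, $\Lambda_h=\langle a,b\rangle$ and $\Lambda_v=\langle x,y\rangle$ are free of rank $2$.

\begin{lem}\label{cubes}
The following identities hold in $\Lambda$:
\begin{equation}\label{twelve}
\renewcommand{\arraystretch}{1.3}
\begin{array}{lll}
a^3\cdot\X=x\cdot\A b\A,\qquad & \A b\A\cdot\X=x\cdot b\A b,\qquad & b\A b\cdot\X=x\cdot\B^3,\\
a^3\cdot\Y=y\cdot\A\B\A, & \A\B\A\cdot\Y=y\cdot\B\A\B, & \B\A\B\cdot\Y=y\cdot b^3,\\
a^3\cdot x=\Y\cdot b\A\B, & b\A\B\cdot x=\Y\cdot\B ab, & \B ab\cdot x=\Y\cdot\A^3,\\
b^3\cdot\Y=\X\cdot\A\B a, & \A\B a\cdot\Y=\X\cdot ab\A, & ab\A\cdot\Y=\X\cdot\B^3.
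\end{array}
\end{equation}
Consequently,
\begin{equation}\label{four}
a^3\X^3=x^3\B^3,\qquad a^3\Y^3=y^3b^3,\qquad a^3x^3=\Y^3\A^3,\qquad b^3\Y^3=\X^3\B^3 .
\end{equation}
\end{lem}

\begin{proof}
Each identity in (\ref{twelve}) is obtained by moving the vertical letter to the left with three applications of (\ref{table}). For example, the first one is
\[
aa(a\X)=a(ay)\A=(a\Y)b\A=x\A b\A .
\]
Here the vertical letter takes the successive values $\X,y,\Y,x$. The corresponding lists for all twelve identities are
\[
\begin{array}{lll}
(\X,y,\Y,x),\qquad & (\X,x,\X,x),\qquad & (\X,\Y,y,x),\\
(\Y,x,\X,y), & (\Y,y,\Y,y), & (\Y,\X,x,y),\\
(x,\X,y,\Y), & (x,y,\X,\Y), & (x,\X,y,\Y),\\
(\Y,y,x,\X), & (\Y,x,y,\X), & (\Y,y,x,\X).
\end{array}
\]
Combining the three identities in each row of (\ref{twelve}) gives (\ref{four}).
\end{proof}

The next proposition contains the two properties of $\Lambda$ on which the construction rests. A direct product of two free groups has the first property, but not the second.

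\begin{prop}\label{key}
\begin{itemize}
\item[(a)] The assignment $a\mapsto a^3$, $b\mapsto\B^3$, $x\mapsto\Y^3$, $y\mapsto\X^3$ defines an endomorphism of $\Lambda$.
\item[(b)] $\Lambda$ is generated by $a^3$, $b^3$, $x$ and $y$.
\end{itemize}
\end{prop}

\begin{proof}
By (\ref{four}), the images of the four relators are
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{ll}
(a^3\Y^3)\B^3\Y^3=y^3b^3\B^3\Y^3=1,\qquad & (a^3\X^3)b^3\X^3=x^3\B^3b^3\X^3=1,\\
a^3y^3(a^3x^3)=a^3y^3\Y^3\A^3=1, & \B^3(\X^3\B^3)y^3=\B^3b^3\Y^3y^3=1.
\end{array}
\]
This proves (a).

Let $M=\langle a^3,b^3,x,y\rangle$. The first and last rows of (\ref{twelve}) show that $M$ contains $\X a^3\X=\A b\A$ and $xb^3\Y=\A\B a$. It therefore contains
\[
(\A\B a)(\A b\A)\,a^3=a ,
\]
and hence also $a(\A b\A)a=b$. This proves (b).
\end{proof}

We now explain where these identities come from. This description will be used only in Subsection \ref{chainsub}.

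\begin{rem}\label{frob}
Let $\mathbb F_9=\mathbb F_3(i)$, where $i^2=-1$, and let $R$ be the twisted polynomial ring over $\mathbb F_9$ in a variable $\tau$ with $\tau\xi=\xi^3\tau$ for $\xi\in\mathbb F_9$. This is a domain with center $\mathbb F_3[\tau^2]$. Inverting the non-zero central elements gives a quaternion division algebra $D$ over the field $Z=\mathbb F_3(\tau^2)$. We have
\[
(1+\xi\tau)(1+\eta\tau)=1+(\xi+\eta)\tau+\xi\eta^3\tau^2 .
\]
In particular, $1+\xi\tau$ and $1-\xi\tau$ are mutually inverse in $D^\times/Z^\times$. Assign to $a,b,x,y$ the elements $1+\xi\tau$ with $\xi=1,\ i,\ 1+i,\ 1-i$, respectively. The relations of $\Lambda$ can be written as
\[
ax=\X\B,\qquad ay=\Y b,\qquad a\X=y\A,\qquad by=x\B .
\]
In each of them the pair $(\xi+\eta,\xi\eta^3)$ is the same on both sides, namely $(-1+i,1-i)$, $(-1-i,1+i)$, $(-i,-1+i)$ and $(1,-1+i)$, respectively. We thus obtain a homomorphism $\Lambda\to D^\times/Z^\times$. Since $(1+\xi\tau)^3=1\pm\xi\tau^3$, the identities (\ref{four}) reflect the ring endomorphism $\tau\mapsto\tau^3$.
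\end{rem}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}[Proof of Theorem \ref{main}]
The elements $a^3$, $x$ and $\Y$ have infinite order in $\Lambda$. So $G$ is obtained from $\Lambda$ by two HNN extensions over infinite cyclic subgroups, and $\Lambda$ embeds in $G$.

(a) Subdivide each of the loops $x$ and $y$ of $K_0$ into three edges, and accordingly cut each square of $K_0$ into three squares by two segments parallel to its horizontal sides. Declare all of the resulting squares to be unit squares. The closed paths $a^3$, $x$ and $\Y$ now all have length $3$. Take two cylinders of circumference $3$ and height $1$, each made of three unit squares. Attach the boundary circles of the first along $a^3$ and $x$, and those of the second along $a^3$ and $\Y$. The resulting complex $K$ has $5$ vertices and $18$ squares, and $\pi_1(K)=G$ by van Kampen's theorem.

We check the links. Call the six edges running across the cylinders \textit{rungs}. Before the cylinders are attached, the link of the base vertex is the complete bipartite graph on the four ends of $a,b$ and the four ends of $x,y$. Each end of a rung at the base vertex adds one new vertex to this link. The new vertex is joined by one edge to each of the two ends of a single loop $a$, $x$ or $y$. These two ends are distinct and lie on the same side of the bipartition, so the link remains simple and bipartite.

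Each of the other four vertices lies in the interior of $x$ or $y$. Its link has two vertices given by the two directions along that loop. Every other vertex of the link comes from a cut or a rung, and is joined to each of these two by one edge and to nothing else. So this link is also simple and bipartite, and $K$ is non-positively curved.

(b) Regard $G$ as an HNN extension with stable letter $t$. The associated subgroups $\langle a^3\rangle$ and $\langle y\rangle$ are proper subgroups of the base group, which contains $\Lambda$. Since $\Lambda_h$ is free on $a,b$, we have $\langle a^3\rangle\cap b\langle a^3\rangle b^{-1}=\{1\}$. Thus Lemma \ref{MO} applies.

(c) By Proposition \ref{key}(a), $\theta$ respects the relations of $\Lambda$. It sends the two remaining relations to $ta^9t^{-1}=\Y^3$ and $sa^9s^{-1}=x^3$, which hold in $G$. So $\theta$ is an endomorphism.

The image of $\theta$ contains $s$, $t$, $a^3$ and $b^3$. It therefore contains $x=sa^3s^{-1}$ and $\Y=ta^3t^{-1}$, and hence all of $\Lambda$ by Proposition \ref{key}(b). So $\theta$ is surjective.

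Suppose that $\theta$ is injective, and hence an automorphism. Applying $\theta^{-n}$ to the equality $\theta^n(a)=a^{3^n}$ gives
\[
a=\bigl(\theta^{-n}(a)\bigr)^{3^n}\qquad\text{for all } n\geq 1 .
\]
Since $a\neq1$, this contradicts part (a) and Lemma \ref{roots}.
\end{proof}

\section{Applications}\label{appl}

\subsection{Biautomaticity, small cancellation and growth}

\begin{proof}[Proof of Corollary \ref{classes}]
Cubulated groups are biautomatic by \cite{NR}, which gives (a).

For (b), identify the five vertices of $K$. The result is the complex of a finite presentation of $G\ast F_4$ in which every relator has length $4$. Its link is the disjoint union of the links of $K$. This graph is simple, so the relators are cyclically reduced and no piece has length greater than $1$. It has no triangles, so $T(4)$ holds. The endomorphism $\theta\ast\mathrm{id}$ of $G\ast F_4$ is surjective and not injective.

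For (c), we use Sambusetti's argument \cite{Sam}; see also the example in the introduction of \cite{Fuj}. Write $e(\Gamma,S)$ for the exponential growth rate of $\Gamma$ with respect to a finite generating set $S$. By \cite{Sam}, if $\Gamma$ is a non-trivial free product other than $D_\infty$, then $e(\Gamma/N,S)<e(\Gamma,S)$ for every $S$ and every infinite normal subgroup $N$. Apply this to the torsion-free cubulated group $\Gamma=G\ast\mathbb Z$ and the kernel $N$ of $\psi=\theta\ast\mathrm{id}$. We obtain $e(\Gamma,\psi(S))<e(\Gamma,S)$ for every finite generating set $S$.
\end{proof}

\subsection{Products of trees}

An action on a tree is \textit{non-elementary} if it preserves no vertex, edge, end or pair of ends. We need Shalom's superrigidity theorem.

\begin{thm}\label{shalom}
(\cite[Thm.\ 0.7]{Shalom}) Let $L_1,L_2$ be compactly generated locally compact groups, and let $\Gamma$ be a cocompact lattice in $L_1\times L_2$ with dense projections. Every minimal non-elementary action of $\Gamma$ on a tree extends to a continuous action of $L_1\times L_2$ which factors through $L_1$ or $L_2$.
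\end{thm}

\begin{proof}[Proof of Theorem \ref{lattice}]
Let $\Gamma$ act freely and cocompactly on $T_1\times T_2$. Then $\Gamma$ is finitely generated and torsion-free. By Lemma \ref{finind} we may assume that $\Gamma$ preserves the factors and inverts no edge of either tree. Passing to subtrees, we may also assume that both actions are minimal. If either projection $\Gamma\to\mathrm{Aut}(T_i)$ has discrete image, then $\Gamma$ is virtually a direct product of two free groups \cite[Prop.\ 1.2]{BM}, so it is residually finite and Hopfian. Assume from now on that neither image is discrete. In particular, neither tree is a point or a line.

Let $V_i$ be the stabilizer of a vertex of $T_i$. Since $T_i$ is locally finite, all stabilizers of points of $T_i$ are commensurable, so $V_i$ is commensurated in $\Gamma$. Moreover, $V_i$ acts freely and cocompactly on the other tree. Hence it is a non-abelian free group of finite rank, and both actions of $\Gamma$ are non-elementary. Let $\theta$ be a surjective endomorphism of $\Gamma$.

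We first claim that $\theta(V_i)\neq\{1\}$. Let $N$ be the normal closure of $V_i$ and let $W=\Gamma/N$. As $N$ is generated by elliptic elements, $T_i/N$ is a tree. The group $W$ acts on it cocompactly with finite stabilizers, so $W$ is virtually free and hence Hopfian. If $\theta(V_i)=\{1\}$, then $\theta$ induces a surjection $W\to\Gamma$. The composition $W\to\Gamma\to W$ is then an isomorphism, so $\Gamma\cong W$. This is impossible because $\Gamma$ is one-ended, and the claim follows. Since $\Gamma$ acts freely on the product, $\theta(V_i)$ cannot fix a point in both trees.

Let $L_i$ be the closure of the image of $\Gamma$ in $\mathrm{Aut}(T_i)$. Let $\Gamma$ act on $T_i$ through $\theta$. This action is minimal and non-elementary, so by Theorem \ref{shalom} it factors through a continuous action of some $L_{j(i)}$. The image of $V_{j(i)}$ in $L_{j(i)}$ has compact closure, so $\theta(V_{j(i)})$ fixes a point of $T_i$. By the claim, $j(1)\neq j(2)$. After replacing $\theta$ by $\theta^2$ if necessary, we may assume that $\theta(V_i)$ fixes a point of $T_i$ for $i=1,2$.

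The group $\theta(V_1)$ is non-trivial and finitely generated, and it acts freely on $T_2$. It is commensurated in $\theta(\Gamma)=\Gamma$, so its minimal subtree is $\Gamma$-invariant and equals $T_2$. Thus $\theta(V_1)$ acts cocompactly on $T_2$, and it is therefore commensurable with $V_1$. By induction, every $\theta^n(V_1)$ is a free group commensurable with $V_1$. The ranks of these groups do not increase, so they are eventually constant. Free groups of finite rank are Hopfian, so $\theta$ is injective on $\theta^n(V_1)$ for some $n$. As $\Gamma$ is torsion-free, it follows that $\theta$ is injective on $V_1$. In the same way, $\theta$ is injective on $V_2$.

Now let $k\in\ker\theta$. For $v\in V_1\cap k^{-1}V_1k$, the elements $v$ and $kvk^{-1}$ of $V_1$ have the same image under $\theta$, so they are equal. Thus $k$ centralizes a finite index subgroup of $V_1$. This subgroup acts minimally and non-elementarily on $T_2$, so $k$ acts trivially on $T_2$. Hence $k\in V_2$, and so $k=1$. This proves the first statement.

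For the second, let $\Gamma$ be a non-trivial fundamental group of a compact non-positively curved square complex. By \cite[Thm.\ A]{CS}, the universal cover has a convex $\Gamma$-invariant subcomplex which either is a product of two unbounded subcomplexes or admits a rank one element of $\Gamma$. In the first case the two factors are trees, so $\Gamma$ is Hopfian by the first statement. In the second case $\Gamma$ is either virtually cyclic, and so Hopfian, or acylindrically hyperbolic \cite{Sisto,Osin}.
\end{proof}

\subsection{Chains of algebraic subgroups}\label{chainsub}

In the terminology of \cite{Wcsc}, the next lemma says that $a$ and $x$ span an anti-torus.

\begin{lem}\label{anti}
For all $k,m\geq1$, the elements $a^k$ and $x^m$ of $\Lambda$ do not commute.
\end{lem}

\begin{proof}
We use Remark \ref{frob}. Put $\eta=1+i$, $P=(1+\tau)^k$ and $Q=(1+\eta\tau)^m$. If $a^k$ and $x^m$ commute, then $PQP^{-1}=\gamma Q$ for some $\gamma\in Z$. Taking reduced norms gives $\gamma^2=1$, so $P$ commutes with $Q^2$.

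Separating even and odd powers, write $P=\alpha+\beta\tau$ and $Q^2=\alpha'+\beta'\eta\tau$, where $\alpha,\beta,\alpha',\beta'$ are central. Both $\beta$ and $\beta'$ are non-zero, because $(1+T)^n\neq(1-T)^n$ in $\mathbb F_3[T]$ for all $n\geq1$. It follows that $\tau$ commutes with $\eta\tau$. This is false, since $\eta^3\neq\eta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{chains}]
Let $\widehat G=\langle G,z\mid [z,a]=[z,b]=1\rangle$. This is the fundamental group of the complex obtained from $K$ by adding a loop $z$ and two squares. The link of the base vertex gains two vertices, each joined to the four ends of $a$ and $b$, so it remains simple and bipartite. Hence $\widehat G$ is cubulated. It is acylindrically hyperbolic by the proof of Theorem \ref{main}(b). Setting $\theta(z)=z$ extends $\theta$ to a surjective, non-injective endomorphism of $\widehat G$.

For $n\geq0$ put $z_n=x^nzx^{-n}$. By Britton's lemma, $a^k$ commutes with $z_n$ if and only if $a^k$ fixes the coset $x^n\Lambda_h$. By (\ref{table}), left multiplication by $a$ permutes the finitely many cosets $u\Lambda_h$, where $u$ is a word of length $n$ in $x^{\pm1},y^{\pm1}$. So there is $k_n\geq1$ such that
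\begin{equation}\label{div}
[a^k,z_n]=1\quad\text{if and only if}\quad k_n \text{ divides } k .
\end{equation}

We claim that $k_n$ divides $k_{n+1}$. Using (\ref{table}) one vertical letter at a time, rewrite $a^kx^{n+1}$ as $uh$, where $u$ is a vertical word of length $n+1$ and $h$ is a horizontal word of length $k$. If $a^k$ fixes $x^{n+1}\Lambda_h$, then $u$ is the word $x^{n+1}$ by Lemma \ref{csc}. Stopping the rewriting after $n$ letters shows that $a^k$ fixes $x^n\Lambda_h$, which proves the claim.

Next, the sequence $(k_n)$ is unbounded. Otherwise some $k\geq1$ is divisible by every $k_n$. The same rewriting then shows that every $x^{-n}a^kx^n$ is an element of $\Lambda_h$ of length at most $k$. Two of these elements must coincide, contrary to Lemma \ref{anti}.

By (\ref{div}), the centralizers of the elements $a^{k_n}$ form an ascending chain, and the centralizers of the sets $\{z_0,\ldots,z_n\}$ form a descending chain. Whenever $k_n<k_{n+1}$, both inclusions are strict, as witnessed by $z_{n+1}$ and $a^{k_n}$, respectively. This happens for infinitely many $n$.
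\end{proof}

For the rest of the paper, $\Gamma$ is hyperbolic relative to $\{H_\lambda\}_{\lambda\in I}$, the set $S$ is a finite relative generating set, and $|g|$ is the word length of $g$ with respect to $S\sqcup\mathcal H$. Call an expression
\[
c_0h_1c_1\cdots h_kc_k,\qquad c_j\in\Gamma,\quad h_j\in H_{\lambda_j},
\]
\textit{reduced} if $c_j\notin H_{\lambda_j}$ whenever $0<j<k$ and $\lambda_j=\lambda_{j+1}$. The following is a variant of \cite[Lem.\ 3.7]{J}.

\begin{lem}\label{long}
For every finite set $C\subseteq\Gamma$ and every $k\geq1$, there is a finite set $E\subseteq\Gamma$ with the following property. If $g=c_0h_1c_1\cdots h_kc_k$ is reduced, all $c_j$ lie in $C$, and no $h_j$ lies in $E$, then $|g|\geq k$.
\end{lem}

\begin{proof}
Let $E$ be given by Lemma \ref{isolated} for the relative generating set $S\cup C$ and $n=3k$. Let $p$ be the path of length $2k+1$ labeled by the given expression, and let $e_j$ be its edge labeled by $h_j$.

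Suppose that $e_i$ and $e_j$ are linked, with $j-i>0$ as small as possible. Since the expression is reduced, $j>i+1$. Close up the part of $p$ strictly between $e_i$ and $e_j$ with at most one $H_{\lambda_i}$-edge. By minimality, $e_{i+1}$ is isolated in the resulting cycle, so $h_{i+1}\in E$. This contradiction shows that no two of the edges $e_j$ are linked.

If $|g|<k$, close up $p$ with a path of fewer than $k$ edges. Each new edge is linked to at most one $e_j$. So some $e_j$ is isolated in a cycle of length at most $3k$, which is again a contradiction.
\end{proof}

\begin{lem}\label{restrict}
The intersection of a Zariski closed subset of $\Gamma$ with $H=H_\lambda$ is Zariski closed in $H$.
\end{lem}

\begin{proof}
It suffices to consider the solutions in $H$ of a single equation $w(\zeta)=1$. Write
\[
w=c_0w_1(\zeta)c_1\cdots w_k(\zeta)c_k ,
\]
where $w_j\in H\ast\langle\zeta\rangle$, $c_j\in\Gamma$, and $c_1,\ldots,c_{k-1}\notin H$. We use induction on $k$. If $k=0$, the set of solutions is empty or all of $H$.

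Let $k\geq1$, and let $E$ be given by Lemma \ref{long} for $C=\{c_0,\ldots,c_k\}$. Every solution $h\in H$ satisfies $w_j(h)=e$ for some $j$ and some $e\in E\cap H$. Let $w_{j,e}$ be obtained from $w$ by replacing $w_j(\zeta)$ with the constant $e$. The set of solutions in $H$ is the finite union of the sets
\[
\{h\in H\mid w_j(h)=e\}\cap\{h\in H\mid w_{j,e}(h)=1\}.
\]
The first set in this intersection is defined by an equation over $H$. The second is closed by induction, since $w_{j,e}$ can be written in the above form with a smaller value of $k$.
\end{proof}

The next fact is well known for finitely generated groups. We include a proof which covers the general case.

\begin{lem}\label{elliptic}
An infinite subgroup $U\leq\Gamma$ on which $|\cdot|$ is bounded is conjugate into some $H_\lambda$.
\end{lem}

\begin{proof}
Fix $k$ with $|u|<k$ for all $u\in U$. Choose distinct elements $u_1,u_2,\ldots$ of $U$ and geodesic words representing them. After passing to a subsequence, these words have the same length, and the letters in each position represent either a single element or pairwise distinct elements. Since $S$ is finite, we may therefore assume that
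\[
u_n=c_0h_{1,n}c_1\cdots h_{m,n}c_m ,
\]
where $m\geq1$, $h_{j,n}\in H_{\lambda(j,n)}$, and for each $j$ the elements $h_{j,n}$ are pairwise distinct. These expressions are reduced because the words are geodesic. We may also assume that the indices $\lambda(1,n)$ are either all equal or pairwise distinct. Let $E$ be a finite set satisfying Lemma \ref{long} for $C=\{c_0,\ldots,c_m,c_mc_0\}$ and all lengths from $k$ to $km$. Discard the finitely many $n$ for which some $h_{j,n}$ lies in $E$.

Consider a product $u_{n_1}\cdots u_{n_k}$ with $n_1<\cdots<n_k$. The concatenated expression can fail to be reduced only at a junction $h_{m,n_i}(c_mc_0)h_{1,n_{i+1}}$. In that case we merge these three factors into a single element of a peripheral subgroup.

If $m\geq2$, we may choose the $n_i$ successively so that no merged element lies in $E$. At least $k$ peripheral factors remain, so the product has length at least $k$, a contradiction. If $m=1$, we get the same contradiction without any merging, unless all $\lambda(1,n)$ are equal to some $\lambda$ and $c_1c_0\in H_\lambda$. Hence every $u_n$ lies in $c_0H_\lambda c_0^{-1}$.

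After conjugating $U$, we may thus assume that $U\cap H_\lambda$ is infinite. Suppose that $u\in U\setminus H_\lambda$. For any $l$, Lemma \ref{long} gives $|(hu)^l|\geq l$ for all but finitely many $h\in U\cap H_\lambda$. This contradicts the boundedness of $U$, so $U\leq H_\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{relhyp}]
Let $U$ be the union of an ascending chain $U_1\leq U_2\leq\ldots$ of algebraic subgroups of $\Gamma$.

Suppose first that $U$ has unbounded orbits in $\mathrm{Cay}(\Gamma,S\sqcup\mathcal H)$. By \cite[Thm.\ 1.1]{Osin}, $\Gamma$ is either virtually cyclic or acylindrically hyperbolic. In the first case every ascending chain of subgroups stabilizes, and in the second case Lemma \ref{Jac} applies.

Now suppose that $U$ has bounded orbits. If $U$ is finite, there is nothing to prove. Otherwise, since conjugation is a Zariski homeomorphism, Lemma \ref{elliptic} allows us to assume that $U\leq H_\lambda$. By Lemma \ref{restrict}, each $U_i$ is an algebraic subgroup of $H_\lambda$, so the chain stabilizes by hypothesis.
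\end{proof}

We have not shown that $G$ is hierarchically hyperbolic, and we do not expect the complex $K$ to provide such a structure. As in \cite{Shep}, the cylinders are attached along lines which span anti-tori. Thus our construction does not settle the following problem.

\begin{question}
Is every hierarchically hyperbolic group Hopfian?
\end{question}

\end{document}
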